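\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\gcr}{\gamma_{\rm cr}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\bPhi}{\boldsymbol\Phi}
\newcommand{\bEta}{\boldsymbol\eta}

\title{Asymptotic stability of $\pi$-kinks in a current-biased 0-$\pi$ Josephson junction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the undamped sine-Gordon equation with a phase jump of $\pi$ and a constant bias current $\gamma$. For $0\le\gamma<2/\pi$ it has a $\pi$-kink, called type~1, which is known to be linearly and Lyapunov stable. We prove that this kink is asymptotically stable for all $\gamma\in[0,2/\pi)$ outside a set which can accumulate only at $2/\pi$. That is, every small perturbation of finite energy tends to zero on bounded intervals. No symmetry, spectral hypothesis or Fermi golden rule is assumed. Golden rules of arbitrarily high order are needed as $\gamma$ approaches $2/\pi$. They are verified by analytic continuation to the critical current and, beyond it, along the branch of unstable type~3 kinks.
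\end{abstract}

\section{Introduction}

A long Josephson junction in which the phase jumps by $\pi$ carries half a flux quantum at the jump \cite{bula,hilg}. This semifluxon is a $\pi$-kink of the 0-$\pi$ sine-Gordon equation. Susanto et al.\ \cite{susa} found three types of $\pi$-kinks in the presence of a bias current $\gamma$. Derks, Doelman, van Gils and Susanto \cite{DDGS} proved that types~2 and~3 are unstable, and that type~1 is linearly and Lyapunov stable below the critical current $\gcr=2/\pi$.

These results do not say whether a perturbed kink returns to rest. The linearization has an internal mode \cite{gold}, which oscillates forever in the linear approximation. It can lose energy only through harmonics that lie in the continuous spectrum. The nonvanishing of the corresponding coupling is called the Fermi golden rule \cite{sigal,SW}. For junctions without a constant bias, Ali, Susanto and Wattis \cite{ASW} derived this decay by a formal multiple-scale expansion.

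For smooth autonomous field equations there is a rigorous theory in the energy space. It covers odd perturbations of the $\phi^4$ kink \cite{KMM}, kinks without internal modes \cite{KMMV}, and odd perturbations of kinks with internal modes \cite{KM,CM}. Recently Chen, Li and Yang \cite{CLY} treated general perturbations with one mode radiating at its second harmonic. They also report parallel work of Kowalczyk and Martel on several modes. The general theorems of \cite{KM,CM,CLY} assume a repulsivity condition and a golden rule, to be checked in each model. They do not apply to the biased junction. Its coefficients are discontinuous, and its kink is neither symmetric nor explicit. Moreover, the internal frequency tends to zero at $\gcr$, so the order of the first radiating harmonic is unbounded. The numerics in \cite{DDGS} also show a second eigenvalue at the edge of the continuous spectrum at $\gcr$.

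In this paper we prove asymptotic stability on the whole interval $[0,\gcr)$, apart from a locally finite set of currents (Theorem~\ref{th:main}). The main new step is the verification of the spectral conditions and of all the golden rules. The nonlinear estimates adapt known tools: the virial inequality of Kowalczyk, Martel and Mu\~noz \cite{KMM2}, the golden rule functional of \cite{KM}, and the refined profiles and cut-off smoothing estimates of Cuccagna and Maeda \cite{CM,CM2}.

Section~\ref{s:model} describes the kinks and states the theorem. Section~\ref{s:spec} locates the eigenvalues, and section~\ref{s:fgr} verifies the golden rules. The nonlinear argument is in section~\ref{s:nl}. Open questions are listed in section~\ref{s:end}. All decimals below are rounded values of elementary functions.

\section{The model and its $\pi$-kinks}\label{s:model}

\subsection{The static kinks}
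The junction is described by
\begin{equation}\label{eq:sG}
\phi_{tt}-\phi_{xx}+\sin(\phi+\theta)=\gamma,\qquad
\theta(x)=0\ \ (x<0),\quad \theta(x)=-\pi\ \ (x>0).
\end{equation}
Put $a=\arcsin\gamma$, $m=\sqrt{\cos a}$ and $\tau=\tan a$. A $\pi$-kink is a static $C^1$ solution $H$ connecting $a$ to $\pi+a$. We write
\[
K=H+\theta,\quad P=H',\quad S=\sin K,\quad V=\cos K,\quad q=m^2-V,
\]
\[
s=K-a,\quad y=s/2,\quad v=y+a,\quad g(s)=\frac{s-\sin s}{1-\cos s}.
\]
The function $g=-\frac{d}{dy}(y\cot y)$ is odd and has nonnegative Taylor coefficients, so it is increasing and convex on $[0,2\pi)$. On both half-lines,
\begin{equation}\label{eq:id}
\begin{gathered}
P^2=2(m^2-\cos K-\gamma s)=4m^2\sin^2y\,(1-\tau g(s)),\\
P'=S-\gamma=2\sin y\cos v,\qquad q=2\sin y\sin v .
\end{gathered}
\end{equation}
Continuity of $P$ shows that $h=H(0)$ satisfies $\gamma=-\frac2\pi\cos h$.

The kinks of types~1 and~3 form one family, parametrized by $h\in[\frac\pi2,\frac{3\pi}2)$ \cite{susa,DDGS}. Type~1 corresponds to $h\le\pi$ and type~3 to $h\ge\pi$. They meet at $\gamma=\gcr$, where $a\approx0.6901$ and $m^2\approx0.7712$. Let $\gamma^*=2/\sqrt{4+\pi^2}\approx0.5370$. There $a=a^*=\arctan\frac2\pi\approx0.5669$ and $m^2\approx0.8436$. Put $h^*=\pi+a^*$.
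\begin{itemize}
\item For $h<h^*$ we have $P>0$. The variable $s$ runs from $0$ to $s_-=h-a$ on $x<0$, and from $s_+=h-\pi-a<0$ to $0$ on $x>0$.
\item For $h=h^*$ we have $P(0)=0$, and $s\equiv0$ on $x>0$.
\item For $h>h^*$, $H$ has a maximum, smaller than $2\pi-a$, at a point $x_T<0$ and decreases afterwards.
\end{itemize}
If $\gamma\ge\gamma^*$, then $|K|\le a$ and hence $q\le0$ on $x>0$.

\subsection{The stability theorem}
The perturbation $u=\phi-H$ satisfies
\begin{equation}\label{eq:u}
u_{tt}+Lu=N(u),\qquad L=-\partial_x^2+V,
\end{equation}
where $N(u)=S+Vu-\sin(K+u)=\frac12Su^2+O(u^3)$. The continuous spectrum of $L$ is $[m^2,\infty)$. We denote the eigenvalues by $\omega_1^2<\omega_2^2<\cdots$ and the normalized eigenfunctions by $Y_k$. By \cite[Theorem 3.1]{DDGS}, the bottom of the spectrum is positive for $h<\pi$, zero for $h=\pi$ (with eigenfunction $P$), and negative for $h>\pi$. Let $X=H^1(\R)\times L^2(\R)$.

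\begin{theorem}\label{th:main}
There is a set $\mathcal E\subset(0,\gcr)$, with finitely many points in $[0,\gamma']$ for each $\gamma'<\gcr$, with the following property. Let $\gamma\in[0,\gcr)\setminus\mathcal E$ and let $H$ be the type~1 kink. If $\delta=\|(u,u_t)(0)\|_X$ is small enough, then $\|(u,u_t)(t)\|_X\le C\delta$ for all $t$, and for every bounded interval $I$,
\[
\lim_{t\to\pm\infty}\|(u,u_t)(t)\|_{H^1(I)\times L^2(I)}=0,\qquad
\int_\R\|(u,u_t)(t)\|_{H^1(I)\times L^2(I)}^{2n}\,dt\le C_I\delta^2 .
\]
Here $n$ is the least integer with $n\omega_1>m$.
\end{theorem}

Since energy is conserved, the convergence cannot hold on the whole line unless $u\equiv0$.

\subsection{Jost solutions}
The invariant manifolds of the saddle point are analytic. Hence, on $\pm x>0$, $s=\xi+O(\xi^2)$ is a real analytic function of $h$ and of $\xi=\xi_\pm(h)e^{-m|x|}$, with $\xi_\pm$ analytic. On functions $e^{-\nu|x|}w(\xi)$, the operator $L-m^2+\mu^2$ acts as $-(m\xi\partial_\xi+\nu)^2+\mu^2-q$. The Frobenius method gives the following fact.
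\begin{itemize}
\item[(F)] If $f$ is analytic and $(\nu+jm)^2\ne\mu^2$ for $j=0,1,\dots$, then $(L-m^2+\mu^2)W=e^{-\nu|x|}f(\xi)$ has a unique solution $e^{-\nu|x|}w(\xi)$ with $w$ analytic. It depends analytically on $(h,\nu,\mu)$, with at most poles at the excluded values.
\end{itemize}
In the same way, for $\mu>-m/2$ the equation $L\psi=(m^2-\mu^2)\psi$ has solutions $\psi_\pm$ equal to $e^{\mp\mu x}f_\pm(\xi)$ on $\pm x>0$, with $f_\pm=1+O(\xi)$. They are analytic in $(\mu,h)$.

Define continuous Pr\"ufer angles by $\cot\vartheta_\pm=\psi_\pm'/\psi_\pm$, with $\vartheta_\pm\in(0,\pi)$ near $\pm\infty$, and put
\[
\Theta(\mu,h)=\vartheta_-(0)-\vartheta_+(0).
\]
By Sturm theory, $\partial_\mu\Theta<0$ for $\mu>0$, and $\omega_k^2=m^2-\mu_k^2$, where $\mu_k>0$ solves $\Theta=(k-1)\pi$. A threshold resonance occurs exactly when $\Theta(0,h)\in\pi\mathbb Z$.

\section{The spectrum of the type 1 kink}\label{s:spec}

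In this section $\frac\pi2\le h\le\pi$. Note that $h\ge\frac\pi2+a$, and that $h\le\pi-a$ exactly when $\gamma\le\gamma^*$.

\begin{lemma}\label{l:count}
For $\gamma\le\gamma^*$, $L$ has exactly one eigenvalue and no threshold resonance, and $2\omega_1>m$. For $\gamma^*\le\gamma\le\gcr$ we have $0<\Theta(0,h)<2\pi$, so $L$ has one or two eigenvalues. If there are two, then $2\omega_2>m$.
\end{lemma}

\begin{proof}
\emph{Existence.} On $x<0$ we have $q/P\ge\sin v/m$, and $v$ covers $(a,a+\frac\pi4)$. On $x>0$, $q$ is negative only for $0<v<a$, where $|q|/P\le\sin v/m$. Since $a<\frac\pi4$, it follows that $\int q\,dx>0$. So $L$ has an eigenvalue.

\emph{The right half-line.} Take $\mu=0$ and $Z=\cos(\frac12\min(K,0))$. For $K\le0$ we have $P^2\ge2(1-\cos K)$, because $\cos a+a\sin a\ge1$. This gives $Z''\le-(1-\cos K)Z$. Hence $Z''+qZ\le0$ on $x>0$. Also
\begin{equation}\label{eq:P0}
P(0)^2=2\big(m^2-\gamma(h-\tfrac\pi2-a)\big)\le2m^2 .
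\end{equation}
By comparison, $\psi_+>0$ on $x\ge0$, and $\psi_+'/\psi_+\le Z'/Z\le1/\sqrt2$ at $x=0$.

\emph{The left half-line.} Let $K_1=1+\frac\pi2-a>1.88$ and $Z=K_1-K=1+\frac\pi2-2v$. Where $Z>0$, convexity of the cotangent gives $Z''+qZ=q(Z-\cot v)\le0$. So $\psi_->0$ while $K<K_1$, for $\mu=0$ and therefore for all $\mu\ge0$.

At fixed $K$, $P$ decreases with $\gamma$. As a function of $K$, $P^2$ increases up to $\pi-a$ and is concave on $[\frac\pi2,\pi]$. Evaluating \eqref{eq:id} at $\gcr$ therefore gives
\[
P>0.648\quad(1.88\le K\le\pi),\qquad P>0.797\quad(1.88\le K\le\pi-a).
\]
A zero of $\psi_-$ in $x\le0$ thus lies within distance $(\pi-1.88)/0.648<1.95$ of the origin. For $\gamma\le\gamma^*$ it lies within $(\frac\pi2-1)/0.797<0.72$.

Take $\mu=0$ again. Since $q\le2$ and $1.95\sqrt2<\pi$, there is at most one such zero, so $\Theta(0,h)<2\pi$. If $\gamma\le\gamma^*$ and there is a zero in $x<0$, then $\psi_-'/\psi_-\ge\sqrt2\cot(0.72\sqrt2)>0.87$ at $x=0$. Hence $\Theta(0,h)<\pi$ for $\gamma\le\gamma^*$.

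\emph{The bound on $\omega_2$.} Suppose that $\gamma\ge\gamma^*$ and $\omega_2^2\le m^2/4$. Since $q\le0$ on $x>0$, the zero of $Y_2$ is negative and $Y_2'/Y_2\le-\frac{\sqrt3}2m<-0.76$ at $x=0$. But $\omega_2^2-V\le\kappa^2$ with $\kappa=1.101$, so comparison from that zero gives $Y_2'/Y_2\ge\kappa\cot(1.95\kappa)>-0.72$. This is a contradiction.

\emph{The bound on $\omega_1$.} Suppose that $\gamma\le\gamma^*$ and $\omega_1^2\le\frac14$, and let $Y=Y_1>0$. On each half-line $(PY'-P'Y)'=-\omega_1^2PY$. Integrating from infinity to the nearest critical point of $Y$ on that half-line gives $(S-\gamma)/s\le\omega_1^2$ at that point.

This quotient is the mean of the cosine between $a$ and $K$. It exceeds $\frac14$ for $-\frac\pi2\le K\le2$, since $\sin2-\gamma-\frac14(2-a)\ge0.409-\frac34\gamma>0$. So $Y'<0$ on $x\ge0$, and $Y'>0$ on the part of $x\le0$ where $K\le2$. Thus $2<h<2.575$.

Where $2\le K\le h$, we have $P>0.98$ (evaluate at $K=2$, $\gamma=\gamma^*$) and $\omega_1^2-V<1.05^2$. On $x>0$ we have $V\ge-\cos h$. Comparison on the two sides gives
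\[
\sqrt{-\cos h-\tfrac14}\ \le\ -\frac{Y'(0)}{Y(0)}\ \le\ 1.05\tan\frac{1.05(h-2)}{0.98}.
\]
The left member is concave in $h$ and the right member is convex. The inequality fails at $h=2$. It also fails at $h=2.575$, where the left member exceeds $0.76$ and the right member is below $0.75$. So it fails in between.
\end{proof}

\begin{lemma}\label{l:mono}
On $[\gamma^*,\gcr]$ the ratios $\omega_k/m$ are strictly decreasing. There is at most one current with a threshold resonance. A second eigenvalue, once present, persists up to and including $\gcr$.
\end{lemma}

\begin{proof}
Fix $e=1-\mu^2/m^2\in[0,1]$ and put $r_\pm=\psi_\pm'/(m\psi_\pm)$. Recall that $\psi_+(0)>0$. It suffices to show that $\frac d{dh}(r_--r_+)|_{x=0}<0$ whenever $r_-=r_+$. Indeed, $\Theta$ then crosses each multiple of $\pi$ upwards as $h$ increases.

Let $Y$ be the common solution, with $Y(0)=1$. As functions of $(s,\tau)$, the $r_\pm$ solve
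\[
r_s=\frac{W-e-r^2}{\sqrt Q},\qquad W=\cos s-\tau\sin s,\quad Q=2(1-\cos s)-2\tau(s-\sin s),
\]
and their values at $s=0$ do not depend on $\tau$. Differentiating in $\tau$, with integrating factor $Y^2$, gives
\[
\partial_\tau r_\pm(s_\pm)=\int_0^{s_\pm}\Big[-\sin s+(W-e-r^2)\frac{s-\sin s}Q\Big]\frac{Y^2\,ds}{\sqrt Q}.
\]
This remains valid across a zero of $Y$, because $Y^2\partial_\tau r$ is a Wronskian.

On the left, $(W-e-r^2)Y^2$ vanishes at $-\infty$ and has $x$-derivative $W_xY^2\le0$. Hence $\partial_\tau r_-\le0$. On the right, $0<Y\le1$ and $1\le W\le1.3$. By comparison $1\le e+r^2\le1.3$. Also $Q\ge2(1-\cos s)\ge\sin^2s$, $|s|\le2a^*<1.14$, and $|g(s)|\le0.4|s|\le|\sin s|$. Hence $|\partial_\tau r_+|\le1.15\cdot1.14$.

Next, $a_h^2=(4/\pi^2-\gamma^2)/(1-\gamma^2)$ is largest at $\gamma^*$, so $0\le a_h\le4/\pi^2$. It follows that $ds_\pm/dh=1-a_h>0.59$. Since $\frac2\pi\le\tau<1$, we also have $\tau_h=(1+\tau^2)a_h<0.9\tau$. Finally $W(s_-)-W(s_+)=-\pi\tau$, and $Q(s_\pm)\le2$ by \eqref{eq:P0}. Altogether,
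\[
\frac d{dh}(r_--r_+)\le\tau\Big(-\frac{0.59\pi}{\sqrt2}+0.9\cdot1.15\cdot1.14\Big)<0.\qedhere
\]
\end{proof}

\section{The Fermi golden rules}\label{s:fgr}

Consider a type~1 kink with $\gamma<\gcr$, and write $\omega=(\omega_1,\omega_2)$. If there is only one eigenvalue, second components are omitted throughout. Let $\mathcal N$ be the set of nonzero multi-indices with $\alpha\cdot\omega<m$. Let $\mathcal R$ be the set of minimal multi-indices with $\alpha\cdot\omega>m$. By Lemma~\ref{l:count}, the elements of $\mathcal R$ have the form $(n,0)$, $(n,1)$ or $(0,2)$, and $\mathcal R=\{(2,0)\}$ for $\gamma\le\gamma^*$.

Put $U_{(1,0)}=Y_1$ and $U_{(0,1)}=Y_2$. For $|\alpha|\ge2$ define recursively
\[
F_\alpha=\text{the coefficient of $z^\alpha$ in }N\Big(\sum_\beta U_\beta z^\beta\Big),\qquad
U_\alpha=\big(L-(\alpha\cdot\omega)^2\big)^{-1}F_\alpha\quad(\alpha\in\mathcal N).
\]
Let $\mu_\alpha^2=m^2-(\alpha\cdot\omega)^2$. By induction, (F) gives on each half-line a solution $w_\alpha$ of $(L-(\alpha\cdot\omega)^2)w=F_\alpha$. It is the only one that is $o(e^{-\operatorname{Re}\mu_\alpha|x|})$, and $U_\alpha$ is obtained by adding Jost solutions to it.

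Let $\Gamma_\alpha\in\R^2$ be the jump of $(w_\alpha,w_\alpha')$ at $x=0$. For $\alpha\in\mathcal R$, Green's formula shows that $\Gamma_\alpha\ne0$ if and only if
\begin{equation}\label{eq:fgr}
\langle F_\alpha,\psi_\alpha\rangle=1\quad\text{for some real bounded solution of }L\psi_\alpha=(\alpha\cdot\omega)^2\psi_\alpha .
\end{equation}
This is the Fermi golden rule. The advantage of $\Gamma_\alpha$ is that it stays analytic when $\alpha\cdot\omega$ drops below $m$.

\begin{proposition}\label{p:fgr}
Outside a set $\mathcal E$ as in Theorem~\ref{th:main}, the following hold:
\begin{enumerate}
\item[(i)] $L$ has no threshold resonance;
\item[(ii)] $\alpha\cdot\omega\ne m$ for all $\alpha$, and $2\omega_2/\omega_1$ is not an integer;
\item[(iii)] $\Gamma_\alpha\ne0$ for all $\alpha\in\mathcal R$.
\end{enumerate}
\end{proposition}

We first show that no $\Gamma_\alpha$ vanishes identically. The proposition is proved at the end of the section.

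\subsection{Zero current and critical current}

\begin{lemma}\label{l:zero}
At $\gamma=0$, $\Gamma_{(2,0)}\ne0$.
\end{lemma}

\begin{proof}
For $x<0$ put $\tilde x=x-\ln(1+\sqrt2)$ and $T=\tanh\tilde x$. Then $V=1-2\sech^2\tilde x$ and $S=-2T\sech\tilde x$. By \cite{DDGS}, $\omega_1^2=\frac14(1+\sqrt5)$, and $Y_1$ is even and proportional to $Y=e^{\mu_1\tilde x}(\mu_1-T)$. Differentiation shows that
\[
w=-\tfrac14e^{2\mu_1\tilde x}(\mu_1-T)\sech\tilde x
\]
solves $(L-4\omega_1^2)w=\frac12SY^2$. The source is odd, so the solution on $x>0$ is $-w(-x)$. The jump $-2w(0)$ is nonzero, because $T=-1/\sqrt2$ at $x=0$.
\end{proof}

\begin{lemma}\label{l:fold}
Let $\alpha=(n,0)$ with $n\ge2$. Alternatively, if there are two eigenvalues at $\gcr$, let $\alpha=(n,1)$ with $n\ge1$. Then $\Gamma_\alpha\ne0$ for all $h<\pi$ close enough to $\pi$.
\end{lemma}

\begin{proof}
As $h\uparrow\pi$ we have $\omega_1\to0$, so $\alpha\in\mathcal N$, and $Y_1\to cP$ with $c>0$. On each half-line, $-SPY_k^2=V'Y_k^2$ is the derivative of $(V-\omega_k^2)Y_k^2-Y_k'^2$. At $h=\pi$, $V$ jumps from $-1$ to $1$, so
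\[
b_k:=\int SY_1Y_k^2\,dx=2cY_k(0)^2 .
\]
This is positive, because $q\le0$ on $x>0$.

Fix $\nu\in(m/2,m)$ with $\nu>\mu_2$ at $h=\pi$. Apart from its pole at $\omega_1^2$, the resolvent near energy $0$ is uniformly bounded on $e^{-\nu|x|}L^\infty$. By induction we get, in this space,
\[
U_{(n,0)}=\omega_1^{2-2n}(A_nY_1+o(1)),\qquad A_1=1,\quad (1-n^2)A_n=\frac{b_1}2\sum_{i=1}^{n-1}A_iA_{n-i},
\]
together with $|F_{(n,0)}|\le C\omega_1^{4-2n}e^{-2\nu|x|}$. Indeed, the cubic and higher terms of $N$ are smaller by a factor $\omega_1^2$. The recursion gives $(-1)^{n-1}A_n>0$.

A second induction gives $\|U_{(n,1)}\|_\infty\le C\omega_1^{1-2n}$ and
\[
F_{(n,1)}=SU_{(n,0)}Y_2+O(\omega_1^{3-2n}e^{-\nu|x|}).
\]
Dividing the $Y_2$-component by $\omega_2^2-(n\omega_1+\omega_2)^2$, we find
\[
\langle U_{(n,1)},Y_2\rangle=-\omega_1^{1-2n}\Big(\frac{A_nb_2}{2n\omega_2}+o(1)\Big).
\]

In both cases $F_\alpha$ decays at a rate that exceeds $\mu_\alpha$ by a fixed amount. The Volterra equation for $w_\alpha$ then gives $\|w_{(n,0)}\|_\infty\le C\omega_1^{4-2n}$ and $\|w_{(n,1)}\|_\infty\le C\omega_1^{2-2n}$. If $\Gamma_\alpha=0$, then $U_\alpha=w_\alpha$, which contradicts the asymptotics of $U_\alpha$.
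\end{proof}

\subsection{Continuation along the type 3 branch}

The index $(0,2)$ does not involve the small frequency, so Lemma~\ref{l:fold} gives no information about it. We follow the second eigenvalue along the type~3 kinks to $\gamma=0$, where it becomes the eigenvalue of Lemma~\ref{l:zero}. On the way we allow it to pass into $\mu\le0$. The next lemma provides barriers for this continuation.

\begin{lemma}\label{l:barrier}
Suppose that $\Theta(0,\pi)>\pi$. Then $\Theta(-\lambda,h)>\pi$ in the following cases:
\begin{enumerate}
\item[(a)] $h=\pi$ or $h=h^*$, and $0\le\lambda<m/2$;
\item[(b)] $\pi\le h\le h^*$ and $\lambda=(\frac12-\epsilon)m$, with $\epsilon>0$ small.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\mu=-\lambda$ we have $f_-=1-\gamma\xi/(m(m-2\lambda))+O(\xi^2)$.

(b) The Jost solutions for $\mu=\pm\lambda$ are independent solutions of the same equation. Hence $\vartheta_+|_{-\lambda}<\vartheta_+|_\lambda$ and $0<\vartheta_-|_{-\lambda}-\vartheta_-|_\lambda<\pi$. As $\lambda\to m/2$, $(m-2\lambda)\psi_-|_{-\lambda}$ tends to a negative multiple of $\psi_-|_{m/2}$. So the last difference tends to $\pi$, uniformly in $h$. Finally $\Theta(m/2,h)>0$, because $\mu_1\ge m$.

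(a) The functions $p_\pm=-\lambda-\psi_\pm'/\psi_\pm$ solve
\begin{equation}\label{eq:ric}
p'=q+2\lambda p+p^2,\qquad p_-(-\infty)=0,\quad p_+(+\infty)=-2\lambda .
\end{equation}
For $x_0\le0$ and $\chi$ with $\chi(x_0)=0$ and $\chi,\chi'=O(e^{mx})$, let
\[
\mathcal Q[\chi]=\int_{-\infty}^{x_0}\Big(\frac{(\chi'-\lambda\chi)^2}q-\chi^2\Big)dx .
\]
With $R=1/p_-$, the integrand equals $(R\chi^2)'+q\big(R\chi-(\chi'-\lambda\chi)/q\big)^2$. Therefore, if $\mathcal Q[\chi]<0$, then $p_-$ vanishes somewhere in $(-\infty,x_0)$. Since $p_-$ starts out positive and $q>0$, this happens only after a zero of $\psi_-$. Afterwards $p_-$ stays positive on $x\le0$, unless $\psi_-$ has a second zero. A second zero gives $\Theta>\pi$ at once.

\emph{The case $h=h^*$.} Here $p_+\equiv-2\lambda\le0$ on $x\ge0$, so it suffices to show $\mathcal Q[P]<0$ with $x_0=0$. Using $P'/q=\cot v$ and integrating by parts,
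\[
\mathcal Q[P]=\int_0^\pi P\Big(\frac1{2\sin^2v}-1\Big)ds-4\lambda\ln\frac\pi2+\lambda^2\int_0^\pi\frac Pq\,ds .
\]
The last integral is at most $m\int_0^\pi ds/\sin v<3.4$, and $\lambda<0.46$. So the terms with $\lambda$ have a nonpositive sum. The bracket is positive only for $s<0.44$, where it is below $0.74$. It is at most $-\frac13$ for $\frac\pi3\le v\le\frac\pi2$, an $s$-interval of length $\frac\pi3$. As $P$ increases up to $v=\frac\pi2$ and $0.44\cdot0.74<\frac\pi9$, the first integral is negative.

\emph{The case $h=\pi$, $\lambda>0$.} Let $\psi$ and $p^0_\pm$ denote $\psi_-$ and $p_\pm$ for $\lambda=0$. By the hypothesis and the proof of Lemma~\ref{l:count}, $\psi$ has exactly one zero in $x\le0$, and $p_-^0(0)>p_+^0(0)\ge0$. So $\psi'$ has a first zero $x_0<0$, and $p^0_-\ge0$ on $[x_0,0]$.

We claim that $\mathcal Q[\psi']<0$. Put $T=-\psi'/q$. Using $\psi''=-q\psi$ and $(\psi^2+qT^2)'=-q'T^2$, we find
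\begin{equation}\label{eq:Q}
\mathcal Q[\psi']=-\lambda\int_{-\infty}^{x_0}(q'-\lambda q)T^2\,dx
=\lambda\int_{-\infty}^{x_0}\Big(q-\lambda\int_{-\infty}^xq\Big)(T^2)'\,dx .
\end{equation}
We determine the signs of the two factors.

First, $(qT')'=-q\,(q+(\ln q)'')\,T$. By \eqref{eq:id} and $P^2\le4m^2\sin^2y$,
\[
q^2\big(q+(\ln q)''\big)=q^3+qS(S-\gamma)-(\sin^2y+\sin^2v)P^2\ge4\gamma\sin^3y\cos y>0 .
\]
Hence $T$ is positive and strictly decreasing on $(-\infty,x_0)$.

Second, \eqref{eq:id} gives $m\int_{-\infty}^xq\,dx\le G(s):=\int_0^s(1-\tau g)^{-1/2}$. The integrand is increasing and convex. At $s=0,\,1,\,2,\,\pi-a$ it is at most $1,\,1.19,\,1.66,\,2.55$. For $K\le\frac\pi2$ we have $s<1$, so $G\le1.19s\le2\gamma s\le2q$. At $K=\pi$ the trapezoidal bound gives $G<3.48<2q$. Since $2q-G$ is concave for $\frac\pi2\le K\le\pi$, we have $G\le2q$ throughout. As $\lambda<m/2$, the bracket in \eqref{eq:Q} is positive. This proves the claim.

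We may now assume that $\psi_-$ has only one zero in $x\le0$ and that $\psi_+$ has none in $x\ge0$, since otherwise $\Theta>\pi$. By \eqref{eq:ric}, $d_\pm=p_\pm-p_\pm^0$ satisfies
\[
d'=2\lambda p^0+(2\lambda+p+p^0)\,d .
\]
Here $p^0\ge0$ on $[x_0,0]$ and on $[0,\infty)$. From $d_-(x_0)>0$ and $d_+(\infty)<0$ we get $d_-(0)>0>d_+(0)$. Thus $p_-(0)>p_+(0)$, which means $\Theta>\pi$.
\end{proof}

\begin{lemma}\label{l:type3}
For $h^*<h<\frac{3\pi}2$, $L$ has at least two eigenvalues.
\end{lemma}

\begin{proof}
Here $q>0$ on $\R$. Let $\psi=\psi_-$ with $\mu=0$, and let $x_a<x_T$ be the point where $K=\pi-a$. We show that $\psi$ has a zero in $(-\infty,x_a]$ and another in $(x_a,\infty)$.

Suppose that $\psi>0$ on $(-\infty,x_a]$. Put $b=P'/P$ and $Z=b\psi-\psi'$. Then $(PZ)'=m^2P\psi$, so $Z>0$. By \eqref{eq:id},
\[
\frac{Z''}Z=2b^2-V-m^2=-\frac{8\gamma\cos v\,(\sin y-y\cos y)}{P^2}\le0 .
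\]
Since $Z'(-\infty)=0$ and $b(x_a)=0$, we get $m^2\psi(x_a)=Z'(x_a)\le0$, a contradiction.

For the second zero, put $\sigma=K-\pi+a$ and $\sigma_T=\sigma(x_T)<\pi$. Let $\chi=\sigma$ on $[x_a,x_T]$ and $\chi=\sigma_T$ afterwards. It suffices to show that $J=\int_{x_a}^\infty(\chi'^2-q\chi^2)\,dx<0$, since $\chi$ can be cut off slowly at infinity. Integration by parts gives
\[
J=-\int_{x_a}^{x_T}q\sigma\Big(\sigma-\tan\frac\sigma2\Big)dx-\sigma_T^2\int_{x_T}^\infty q\,dx ,
\]
which is negative if $\sigma_T\le2.3$. If $\sigma_T>2.3$, we use $|P|\le2$, the bound $q/|P|\ge\cos\frac\sigma2$ on $x<0$, and $\sigma(0-)\le\frac\pi2$. They give
\[
J\le2\sigma_T-\int_0^{2.3}\sigma^2\cos\frac\sigma2\,d\sigma-\sigma_T^2\int_{\pi/2}^{2.3}\cos\frac\sigma2\,d\sigma
\le2\sigma_T-2.56-0.41\sigma_T^2<0.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:02}
If some type~1 kink has a second eigenvalue, then $\Gamma_{(0,2)}$ does not vanish on any interval of currents.
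\end{lemma}

\begin{proof}
We first extend $\Gamma_{(0,2)}$ to all $h$ and all $\mu>-m/2$. Let $Y=\psi_+(0)\psi_-$ on $x<0$ and $Y=\psi_-(0)\psi_+$ on $x>0$. Solve $(L-4(m^2-\mu^2))w=\frac12SY^2$ by (F). The denominators are $4jm\mu+(j^2+3)m^2>0$. So the jump $\Gamma(\mu,h)$ of $(w,w')$ is analytic. At $\mu=\mu_2(h)$ it is a nonzero multiple of $\Gamma_{(0,2)}$, provided $Y_2(0)\ne0$.

Suppose the lemma is false. By Lemma~\ref{l:mono} and analyticity, the real analytic set $\mathcal Z=\{\Theta=\pi,\ \Gamma=0\}$ contains the curve $\mu=\mu_2(h)$ near $h=\pi$. Consider the rectangle
\[
\pi\le h\le h^*,\qquad -\tfrac12+\epsilon\le\mu/m\le2 .
\]
In it, $\mathcal Z$ is a finite graph. Its interior vertices have even degree, because a real analytic curve has an even number of half-branches at each point \cite{sull}.

The graph avoids the top side, since $L\ge-1$. By Lemma~\ref{l:barrier} it avoids the bottom side, and it can meet the sides $h=\pi$ and $h=h^*$ only at $\mu=\mu_2(h)>0$. The point on $h=\pi$ has degree one. The number of vertices of odd degree is even, so an edge also ends on $h=h^*$. By analyticity and Lemma~\ref{l:type3},
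\begin{equation}\label{eq:van}
\Gamma(\mu_2(h),h)=0\qquad\text{for }h^*\le h<\tfrac{3\pi}2 .
\end{equation}

As $h\to\frac{3\pi}2$, the kink splits into a distant fluxon and a semifluxon of opposite polarity \cite[section 3.3]{DDGS}. Mark the quantities of Lemma~\ref{l:zero} by a superscript $0$. Then $S\to-S^0$ locally uniformly, and
\[
V=V^0-2\sech^2(x+\ell)+o(1)\quad\text{uniformly, with }\ell\to\infty .
\]
The two wells have the single eigenvalues $\frac14(1+\sqrt5)$ and $0$. Localizing in the two wells shows that $\omega_2^2\to\frac14(1+\sqrt5)$ and $Y_2\to Y_1^0$ in $L^2$, up to sign.

Let $\psi^0$ be given by Lemma~\ref{l:zero} and \eqref{eq:fgr}. Let $\psi$ solve $L\psi=4\omega_2^2\psi$ with the same Cauchy data at $0$. Then $\psi\to\psi^0$ locally uniformly. Moreover $\psi$ is uniformly bounded, since $4\omega_2^2-V\ge2$ and $V$ has uniformly bounded variation. Hence $\int\frac12SY_2^2\psi\,dx\to-1$. Since $Y_1^0(0)\neq0$, this contradicts \eqref{eq:van}.
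\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:fgr}]
On $[0,\gamma']$, $\omega_1$ is bounded below, so only finitely many multi-indices occur. By Lemmas~\ref{l:count} and~\ref{l:mono}, (i) and the first part of (ii) fail at only finitely many currents. The ratio $\omega_2/\omega_1$ is analytic, and it is not constant because it tends to infinity at $\gcr$.

Fix $\alpha$, and let $h_\alpha$ be the infimum of the $h$ with $\alpha\in\mathcal R$. By Lemmas~\ref{l:count} and~\ref{l:mono}, every nonzero $\beta<\alpha$ stays in $\mathcal N$ on $(h_\alpha,\pi)$. So $\Gamma_\alpha$ is meromorphic on this interval. By Lemmas~\ref{l:fold} and~\ref{l:02} it is not identically zero.

It remains to exclude accumulation at $h_\alpha$. By (F), $\Gamma_\alpha$ is, up to the normalization of the $Y_k$, a meromorphic function of $h$ and of the $\mu_\beta$ with $\beta<\alpha$. Each $\mu_\beta$ has a convergent Puiseux expansion in $h-h_\alpha$. At the birth of the second eigenvalue this follows by applying the Weierstrass preparation theorem to $\Theta-\pi$. So the zeros of $\Gamma_\alpha$ do not accumulate at $h_\alpha$. The same argument applies to the integer values of $2\omega_2/\omega_1$. Finally, $0\notin\mathcal E$ by Lemmas~\ref{l:count} and~\ref{l:zero}.
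\end{proof}

\section{Asymptotic stability of the type 1 kink}\label{s:nl}

We now prove Theorem~\ref{th:main}. Fix $\gamma\notin\mathcal E$. By time reversal it suffices to consider $t\ge0$. Write $\mathbf u=(u,u_t)$ and $\mathbf A(u_1,u_2)=(u_2,-Lu_1)$. The conserved energy is $\frac12\|u_t\|^2+\frac12\langle Lu,u\rangle+O(\|u\|_{H^1}^3)$, and $L$ is positive definite. So the solution is global and $\|\mathbf u(t)\|_X\lesssim\delta$. The identities below hold for data in $H^2\times H^1$, and in integrated form for all data by density. Let $P_d$ be the projection onto the $Y_k$, acting on each component, and let $P_c=1-P_d$.

\subsection{Decomposition of the solution}
Put
\[
\rho(z)=\sum_{\alpha\in\mathcal R}|z^\alpha|,\qquad F(z)=\sum_{\alpha\in\mathcal R}(z^\alpha+\bar z^\alpha)F_\alpha .
\]
As in \cite{CM}, we construct a real polynomial
\[
\bPhi(z)=(\Phi,\Phi_2)=\sum_{\alpha+\beta\in\mathcal N\cup\mathcal R}z^\alpha\bar z^\beta\bPhi_{\alpha\beta}
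\]
with linear part $2\operatorname{Re}\sum z_k(Y_k,i\omega_kY_k)$. We also construct a polynomial vector field $\Lambda_k(z)=z_k\big(i\omega_k+\varpi_k(|z_1|^2,|z_2|^2)\big)$ with $\varpi_k(0)=0$. They are required to satisfy
\begin{equation}\label{eq:prof}
D\bPhi(z)\Lambda(z)=\mathbf A\bPhi+(0,N(\Phi)-F(z))+O(|z|\rho).
\end{equation}

The coefficient of $z^\alpha\bar z^\beta$ prescribes $(i(\alpha-\beta)\cdot\omega-\mathbf A)\bPhi_{\alpha\beta}$ in terms of lower orders. For $z^\alpha$ and $\bar z^\alpha$ with $\alpha\in\mathcal R$ we take the coefficient of $\bPhi$ to be zero, which leaves the term $F$. In all other cases $|(\alpha-\beta)\cdot\omega|<m$. By Proposition~\ref{p:fgr}(ii), the operator is then invertible unless $\alpha-\beta$ is plus or minus a unit vector. In that case a coefficient of $\varpi_k$ is chosen to make the equation solvable.

The $\varpi_k$ do not affect the holomorphic monomials, so the first component of $\bPhi_{\alpha0}$ is indeed $U_\alpha$ for $\alpha\in\mathcal N$. All remaining monomials are $O(|z|\rho)$. For some $c\in(0,m/5)$, the coefficients and the remainder are $O(e^{-5c|x|})$, and so are the derivatives of their first components.

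Define $z(t)$ by $P_d\mathbf u=P_d\bPhi(z)$, and put $\bEta=(\eta,\eta_2)=\mathbf u-\bPhi(z)$. Then $P_d\bEta=0$ and $|z|+\|\bEta\|_X\lesssim\delta$. Let $M=\|e^{-c|x|}\eta\|_{L^2}$. We have $N(\Phi+\eta)-N(\Phi)-N(\eta)=O(|\Phi\eta|)$ and $P_cD\bPhi=O(|z|)$. Projecting \eqref{eq:u} and using \eqref{eq:prof} gives $|\dot z-\Lambda(z)|\lesssim\rho+\delta M$ and
\begin{equation}\label{eq:eta}
\partial_t\bEta=\mathbf A\bEta+(0,P_cF(z)+N(\eta))+\mathbf E,\qquad \|e^{3c|x|}\mathbf E\|_X\lesssim\delta(\rho+M).
\end{equation}
Since $|\alpha|\ge2$ for $\alpha\in\mathcal R$, it also gives
\begin{equation}\label{eq:z}
\tfrac d{dt}z^\alpha=i(\alpha\cdot\omega)z^\alpha+O(\delta(\rho+M)),\qquad\alpha\in\mathcal R .
\end{equation}

\subsection{A linear estimate}

\begin{lemma}\label{l:smooth}
If $\partial_t\mathbf w=\mathbf A\mathbf w+\mathbf f$ on $[0,T]$, then the first component of $\mathbf w$ satisfies
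\[
\|e^{-c|x|}P_cw_1\|_{L^2_tL^2_x}\lesssim\|\mathbf w(0)\|_X+\|\mathbf f\|_{L^1_xL^2_t},
\]
uniformly in $T$.
\end{lemma}

\begin{proof}
Write $\Omega^2=m^2+k^2$ with $\operatorname{Im}k\ge0$. The Jost solutions obey $|e^{\mp ikx}\psi_\pm|\lesssim1+\max(\mp x,0)$. In the absence of a threshold resonance, their Wronskian has modulus $\gtrsim\langle k\rangle$ away from the eigenvalues \cite{DT}. So the kernel of $\langle\Omega\rangle(L-\Omega^2)^{-1}P_c$ is $O(\langle x\rangle)$, uniformly in its second variable and in $\Omega\notin\R$. Near the eigenvalues this follows from the maximum principle. Plancherel's theorem in $t$ and Minkowski's inequality now bound the contribution of $\mathbf f$.

For the same reasons, the generalized eigenfunctions are $O(\langle x\rangle|k|/\langle k\rangle)$. Expand the free evolution in them and apply Plancherel's theorem in $t$. The Jacobian is $O(\langle k\rangle/|k|)$, so the $L^2_t$ norm at the point $x$ is $O(\langle x\rangle\|\mathbf w(0)\|_X)$.
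\end{proof}

\subsection{Local decay}
We choose $A$ large, and then $\delta$ so that $\delta A^2$ is small. Implicit constants do not depend on $A$, $\delta$ or $T$. Let $\|\cdot\|_T$ be the norm of $L^2(0,T)$, and put
\[
\zeta=\sech(x/A),\quad\tilde\eta=\zeta\eta,\quad D=\|\tilde\eta_x\|_{L^2}+M+\rho,\quad
\mathcal W^2=\int\zeta^4(\eta^2+\eta_x^2+\eta_2^2)\,dx .
\]
Note that $|\tilde\eta(x)|\lesssim\langle x\rangle^{1/2}D$, so $\int\zeta^4(\eta^2+\eta_x^2)\lesssim A^2D^2$. By \eqref{eq:eta},
\[
\frac d{dt}\int\zeta^4\eta\eta_2\,dx\ge\frac12\int\zeta^4\eta_2^2\,dx-CA^2D^2 .
\]
Hence
\begin{equation}\label{eq:W}
\|\mathcal W\|_T\lesssim\delta+A\|D\|_T .
\end{equation}

\emph{The virial estimate.} Let $\mathcal I=\int\big(A\tanh(x/A)\eta_x+\frac12\zeta^2\eta\big)\eta_2\,dx$, so that $|\mathcal I|\lesssim A\delta^2$. The coefficients of $L$ and $N$ differ from their common limits at $\pm\infty$ by $O(e^{-m|x|})$. We treat these differences as sources, so no discontinuous function is differentiated. Integration by parts in the other terms gives
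\[
\dot{\mathcal I}=-\int\tilde\eta_x^2+\frac1{2A^2}\int\zeta^2\tilde\eta^2+O\Big(\int\zeta^2|\eta|^3+(M+\rho)D+\delta D\mathcal W\Big).
\]
The operator $-\partial_x^2-2A^{-2}\zeta^2$ annihilates $\tanh(x/A)$, so it is nonnegative on functions vanishing at $0$. Applying this to $\tilde\eta-\eta(0)$ bounds the second term by $\frac12\int\tilde\eta_x^2+2\eta(0)^2/A$. For the cubic term, as in \cite{KMM2},
\[
\int\zeta^2|\eta|^3=-3A\int\sinh\frac xA\,|\tilde\eta|\tilde\eta\tilde\eta_x\le3A\|\eta\|_\infty^{1/2}\Big(\int\zeta^2|\eta|^3\Big)^{1/2}\|\tilde\eta_x\|_{L^2}.
\]
So this term is $O(\delta A^2\int\tilde\eta_x^2)$ and can be absorbed. With \eqref{eq:W},
\begin{equation}\label{eq:vir}
\int_0^T\|\tilde\eta_x\|_{L^2}^2\,dt\lesssim A\delta^2+\|M+\rho\|_T\|D\|_T+A^{-1}\|D\|_T^2 .
\end{equation}

\emph{The smoothing estimate.} Let $\chi(x)=\chi_0(x/A)$, where $\chi_0$ is smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Then
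\begin{equation}\label{eq:cut}
\partial_t(\chi\bEta)=\mathbf A(\chi\bEta)+(0,\chi P_cF+f)+\chi\mathbf E,\qquad f=\chi N(\eta)-2\chi'\eta_x-\chi''\eta .
\end{equation}
On $|x|\le2A$ we have $\|\eta\|_{L^2}\lesssim AD$ and $\|\eta_x\|_{L^2}\lesssim D$, so $\|f\|_{L^2}\lesssim D/A$. By the Cauchy--Schwarz inequality on the support of $f$,
\[
\|f\|_{L^1}\lesssim A^{-1/2}D,\qquad \|f\|_{L^1_xL^2_t}\lesssim A^{-1/2}\|D\|_T .
\]
Moreover $\eta-P_c(\chi\eta)=P_c((1-\chi)\eta)$ contributes only $O(e^{-cA/2}D)$ to $M$. Lemma~\ref{l:smooth} therefore yields
\begin{equation}\label{eq:M}
\|M\|_T\lesssim\delta+\|\rho\|_T+A^{-1/2}\|D\|_T .
\end{equation}

\emph{Damping of the modes.} For $\alpha\in\mathcal R$ take $\psi_\alpha$ from \eqref{eq:fgr}. It is orthogonal to the $Y_k$. Put $\Omega=\alpha\cdot\omega$ and $B=\int\chi\psi_\alpha(\eta_2+i\Omega\eta)\,dx$, so that $|B|\lesssim A^{1/2}\mathcal W$. By \eqref{eq:cut},
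\[
\dot B=i\Omega B+\langle F(z),\psi_\alpha\rangle+O(A^{-1/2}D).
\]
Together with \eqref{eq:z}, this gives
\[
\tfrac d{dt}(\bar z^\alpha B)=\bar z^\alpha\langle F(z),\psi_\alpha\rangle+O(A^{-1/2}D^2+\delta A^{1/2}D\mathcal W).
\]
The first term on the right is $|z^\alpha|^2$ plus multiples of $\bar z^\alpha\bar z^\beta$ with $\beta\in\mathcal R$, and of $\bar z^\alpha z^\beta$ with $\beta\in\mathcal R\setminus\{\alpha\}$. These monomials have nonzero frequencies by Proposition~\ref{p:fgr}(ii). By \eqref{eq:z}, each is a multiple of its own time derivative up to $O(\delta D^2)$. We integrate, sum over $\alpha$ and use \eqref{eq:W} to get
\begin{equation}\label{eq:rho}
\|\rho\|_T^2\lesssim A^{1/2}\delta^2+A^{-1/2}\|D\|_T^2 .
\end{equation}

\emph{End of the proof.} Estimates \eqref{eq:vir}, \eqref{eq:M} and \eqref{eq:rho} give $\|D\|_T^2\lesssim A\delta^2+A^{-1/2}\|D\|_T^2$. Fix $A$ large and let $T\to\infty$. With \eqref{eq:W} we obtain
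\[
\int_0^\infty\Big(\sum_{\alpha\in\mathcal R}|z^\alpha|^2+\mathcal W^2\Big)dt\le C\delta^2 .
\]
The integrand has a bounded derivative, by \eqref{eq:eta}, \eqref{eq:z} and one integration by parts. So it tends to zero. The set $\mathcal R$ contains $(n,0)$, and it contains $(0,2)$ if there is a second mode. Hence $z(t)\to0$ and $\int_0^\infty|z|^{2n}dt\le C\delta^2$. Since $\|\mathbf u\|_{H^1(I)\times L^2(I)}\le C_I(|z|+\mathcal W)$, Theorem~\ref{th:main} follows.\qed

\section{Conclusions}\label{s:end}

Radiation alone brings a weakly perturbed type~1 semifluxon back to rest, for all subcritical bias currents outside a locally finite set. At these currents there is in particular no time-periodic wobbling semifluxon close to the static one in energy.

The proof does not locate the set $\mathcal E$, and it does not show that asymptotic stability fails there. Each golden rule can fail only if two real functions of one parameter vanish together, so the golden rules may well hold without exception. The currents with $n\omega_1=m$ do occur, and they need a different argument. The proof also leaves open whether a second eigenvalue actually appears below $\gcr$, since it covers both possibilities. The discrete junction of \cite{DDGS} is not treated here. Its continuous spectrum is bounded, so the harmonics of an internal mode can miss it altogether.

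\end{document}
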